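\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.4in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\p}{\partial}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\area}{\mathrm{area}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Mass}{\mathbf{M}}

\title[Isoperimetry in Gromov hyperbolic manifolds]{The linear isoperimetric inequality in Gromov hyperbolic manifolds without bounded geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

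\begin{abstract}
We show that every Gromov hyperbolic Hadamard manifold satisfies a linear isoperimetric inequality for domains, with no lower curvature bound and no covering hypothesis. This settles the isoperimetric gap problem for cycles of codimension one in Hadamard manifolds of asymptotic rank one. More generally, a complete simply connected $\delta$-hyperbolic $n$-manifold has Cheeger constant at least $\sqrt{n}/(48\delta)$ if it has no conjugate points, and at least $(n-1)/(192\delta)$ if it has no focal points. We prove that both bounds are optimal in every dimension up to a universal factor.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we prove a large scale version of the theorems of McKean \cite{McK70} and Yau \cite{Yau75} on negatively curved manifolds. For a Hadamard $n$-manifold with sectional curvatures $\leq -1$, these theorems state that the spectrum of the Laplacian is bounded below by $(n-1)^{2}/4$ and that every bounded smooth domain $\Omega$ satisfies $\area(\p\Omega) \geq (n-1)\vol(\Omega)$. We will replace the negative upper bound on curvature by Gromov hyperbolicity. This allows the manifold to be flat on some open sets and arbitrarily curved on others. Nevertheless both inequalities survive, with the same dependence on the dimension.

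The problem belongs to a circle of questions around Gromov's isoperimetric gap conjecture \cite[\S 6.B$_2$]{Gro93}. In its form without a group action, the question is whether each $k$-cycle in a Hadamard space of asymptotic rank $\nu \leq k$ has a filling whose mass is bounded linearly by the mass of the cycle. The spaces with $\nu \leq 1$ are exactly the Gromov hyperbolic ones \cite{Wen11}. For these the linear inequality is classical when $k = 1$, while for $k \geq 2$ Wenger \cite[Theorem 1.6]{Wen11} obtained every exponent greater than $1$.

The linear inequality for $k \geq 2$ has so far required further control on the space. Lang \cite{Lan00} proved it in the setting of hyperbolic groups. For domains in Gromov hyperbolic manifolds of bounded local geometry it was studied by Cao \cite{Cao00} and by Mart\'inez-P\'erez and Rodr\'iguez \cite{MR18}. Recently Peteranderl \cite[Theorem 1.2]{Pet26} proved it, in every rank, for Hadamard spaces of finite asymptotic Nagata dimension. This class includes all Hadamard $3$-manifolds. On the other hand Stadler \cite{Sta26} showed that Peteranderl's covering hypothesis cannot be dropped when $\nu \geq 2$. His counterexamples are geodesically complete spaces of dimension $\nu+1$ in which the inequality fails for boundaries of domains, that is, in codimension one. We show that in rank one this failure cannot occur in a Hadamard manifold of any dimension.

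We need a few definitions to state the results. All manifolds are smooth, connected, complete Riemannian manifolds without boundary, of dimension at least $2$. For points $x,y,o$ in a metric space we write
\[
(x|y)_{o} = \tfrac{1}{2}\big(d(x,o)+d(y,o)-d(x,y)\big).
\]

\begin{defn}\label{def:hyperbolic}
Let $\delta > 0$. A metric space is \emph{$\delta$-hyperbolic} if any four points $x,y,z,o$ satisfy
\begin{equation}\label{four point}
(x|z)_{o} \geq \min\{(x|y)_{o},(y|z)_{o}\}-\delta.
\end{equation}
\end{defn}

The \emph{Cheeger constant} of a manifold $M$ is
\[
h(M) = \inf_{\Omega} \frac{\area(\p\Omega)}{\vol(\Omega)},
\]
where $\Omega$ ranges over the nonempty bounded open sets with smooth boundary. We write $\la_{0}(M)$ for the bottom of the spectrum of the Laplacian. A simply connected manifold without conjugate points has infinite injectivity radius. If it also has no focal points then its distance functions are convex. Hadamard manifolds have no focal points.

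Our first theorem makes no assumption on curvature.

\begin{thm}\label{conjugate theorem}
Let $M$ be a $\delta$-hyperbolic $n$-manifold with injectivity radius at least $28\delta$. Then
\[
h(M) \geq \frac{\sqrt{n}}{48\,\delta}.
\]
In particular this bound holds for every simply connected $\delta$-hyperbolic $n$-manifold without conjugate points.
\end{thm}

In the absence of focal points the order of magnitude improves to that of Yau's inequality.

\begin{thm}\label{focal theorem}
Let $M$ be a simply connected $\delta$-hyperbolic $n$-manifold without focal points. Then
\[
h(M) \geq \frac{n-1}{192\,\delta}.
\]
\end{thm}

The consequence for the filling problem is the following. Here $\Mass$ denotes the mass of an integral current.

\begin{cor}\label{filling corollary}
Let $M$ be a $\delta$-hyperbolic Hadamard $n$-manifold. Then every compactly supported integral $(n-1)$-cycle $T$ bounds a compactly supported integral $n$-current $V$ with
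\[
\Mass(V) \leq \frac{192\,\delta}{n-1}\,\Mass(T).
\]
Furthermore $\la_{0}(M) \geq (n-1)^{2}/(384\,\delta)^{2}$.
\end{cor}

As far as we know, even the positivity of $h(M)$ in this setting is new for $n \geq 4$.

\begin{ex}\label{hyperbolic space}
Real hyperbolic space $\mathbb{H}^{n}$ is $(\log 2)$-hyperbolic for every $n$ \cite{NS16}, and it has $h = n-1$ and $\la_{0} = (n-1)^{2}/4$. Thus Theorem \ref{focal theorem} and Corollary \ref{filling corollary} can be improved at most by a universal factor.
\end{ex}

The loss of a factor $\sqrt{n}$ in Theorem \ref{conjugate theorem} is also unavoidable.

\begin{thm}\label{sharp theorem}
There is a universal constant $\delta_{0}$ such that for each $n \geq 2$ there is a complete $\delta_{0}$-hyperbolic metric on $\R^{n}$ without conjugate points that has $h \leq 2\sqrt{n}$ and $\la_{0} \leq 5n$.
\end{thm}

This loss disappears if the boundary of a set is measured at the scale $\delta$. We write $N_{t}(E)$ for the closed $t$-neighborhood of a set $E$.

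\begin{thm}\label{expansion theorem}
Let $M$ be a $\delta$-hyperbolic $n$-manifold with injectivity radius at least $16\delta$. Then every Borel set $E \subset M$ satisfies
\[
\vol(N_{8\delta}(E)) \geq \tfrac{1}{4}e^{n/8}\,\vol(E).
\]
Consequently $n \leq 64\,\delta H+12$, where $H = \liminf_{R \rightarrow \infty} R^{-1}\log \vol(B(o,R))$ is the lower volume entropy.
\end{thm}

\begin{rem}\label{limitations}
Hyperbolicity alone does not imply that $h(M) > 0$, as one sees by attaching unit spheres to $\mathbb{H}^{n}$ along thinner and thinner necks. We also stress that we solve the filling problem only in codimension one and only for manifolds. We do not obtain a linear filling inequality for $k$-cycles with $2 \leq k \leq n-2$. Proposition \ref{submanifold} records what our method gives in higher codimension.
\end{rem}

The lower bounds come from comparing two descriptions of the distance $r$ to a basepoint. Hyperbolicity forces $r$ to change at nearly unit speed along any long minimizing geodesic. However, the derivative of $r$ in a random unit direction has mean absolute value at most $1/\sqrt{n}$. Since the geodesic flow preserves Liouville measure, a definite proportion of the geodesics starting in a bounded domain must therefore leave it quickly. No covers or discretizations of $M$ are involved, which is why the local geometry plays no role. For Theorem \ref{focal theorem} we use instead the geodesics of a conformal deformation of $M$, with the conformal factor chosen according to the test function.

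The use of Liouville measure to prove isoperimetric and eigenvalue inequalities goes back to Croke \cite{Cro80}. Averaging the derivative of a Lipschitz function over the unit tangent bundle in order to constrain the large scale behavior of geodesics is a step in Burago and Ivanov's proof of the Hopf conjecture \cite{BI94}. The flow in the proof of Theorem \ref{focal theorem} is known as a Gaussian thermostat \cite{DM96}, \cite{Woj00}. The examples of Theorem \ref{sharp theorem} place a spherical cap in a negatively curved manifold, in the spirit of Gulliver \cite{Gul75}.

The paper is arranged as follows. Section \ref{sec:hyperbolic} contains the two descriptions of $r$ mentioned above. We combine them in Section \ref{sec:conjugate} to prove Theorems \ref{conjugate theorem} and \ref{expansion theorem}. Section \ref{sec:conformal} introduces the conformal deformation and proves Theorem \ref{focal theorem} and Corollary \ref{filling corollary}. The examples are constructed in Section \ref{sec:examples}.

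\section{Hyperbolicity and Liouville measure}\label{sec:hyperbolic}

\subsection{Definitions}
Let $M$ be an $n$-manifold. Integrals over $M$ are taken with respect to volume, and we write $s_{+} = \max\{s,0\}$. A \emph{test function} is a nonnegative smooth function with compact support. Suppose that for some $c > 0$ every test function satisfies
\begin{equation}\label{functional}
c\int_{M} u \leq \int_{M}|\nabla u|.
\end{equation}
By the usual smooth approximation, \eqref{functional} then holds for all nonnegative compactly supported functions of bounded variation, with the total variation on the right. Taking indicator functions gives $h(M) \geq c$. We will always bound $h(M)$ in this way.

We write $\pi: SM \rightarrow M$ for the unit tangent bundle and set $SE = \pi^{-1}(E)$ for $E \subset M$. The \emph{Liouville measure} $\mu$ on $SM$ is obtained by integrating the uniform probability measures $\sigma_{x}$ on the fibers $S_{x}M$ against volume. Thus $\mu(SE) = \vol(E)$. It is invariant under the geodesic flow and under the flip $v \mapsto -v$.

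For $\xi \in T_{x}M$ the mean of $\langle \xi,v\rangle^{2}$ over $S_{x}M$ is $|\xi|^{2}/n$. Symmetry and the Cauchy--Schwarz inequality therefore give
\begin{equation}\label{sphere mean}
\int_{S_{x}M} \langle \xi,v\rangle_{+}\, d\sigma_{x}(v) \leq \frac{|\xi|}{2\sqrt{n}}.
\end{equation}
When $|\xi| \leq 1$ we also have the standard estimate for spherical caps \cite[Lemma 2.2]{Bal97},
\begin{equation}\label{cap}
\sigma_{x}\{v: \langle \xi,v \rangle > \tfrac{1}{2}\} \leq e^{-n/8}.
\end{equation}

\begin{defn}\label{def:admissible}
A smooth flow $\phi_{t}$ on $SM$, defined for all $t \in \R$, is \emph{admissible} if the curves $\gamma_{v}(t) = \pi(\phi_{t}v)$ satisfy
\[
\gamma_{v}'(t) = \phi_{t}v, \qquad \gamma_{-v}(t) = \gamma_{v}(-t),
\]
and if $\phi_{t}$ preserves the measure $(w\circ \pi)\mu$ for some smooth function $w > 0$ on $M$.
\end{defn}

The geodesic flow is admissible with $w = 1$.

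\subsection{Distance functions along curves}
The next lemma is the only place where hyperbolicity enters the proofs of our lower bounds.

\begin{lem}\label{escape}
Let $X$ be a $\delta$-hyperbolic space, let $o \in X$, and set $r = d(o,\cdot)$. Then any $1$-Lipschitz curve $\gamma:[-\ell,\ell] \rightarrow X$ satisfies
\[
\max\{r(\gamma(\ell)),r(\gamma(-\ell))\}-r(\gamma(0)) \geq d(\gamma(-\ell),\gamma(\ell))-\ell-2\delta.
\]
\end{lem}

\begin{proof}
Put $x = \gamma(-\ell)$, $y = \gamma(0)$, and $z = \gamma(\ell)$. Expanding the Gromov products in \eqref{four point} gives
\[
d(x,z)+r(y) \leq \max\{d(x,y)+r(z),\, d(y,z)+r(x)\}+2\delta.
\]
The lemma follows since $d(x,y) \leq \ell$ and $d(y,z) \leq \ell$.
\end{proof}

Now let $r$ be any $1$-Lipschitz function on an $n$-manifold $M$. We define a Borel function $f: SM \rightarrow [0,1]$ by
\begin{equation}\label{define f}
f(v) = \langle \nabla r(\pi v),v\rangle_{+}
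\end{equation}
when $r$ is differentiable at $\pi v$, and by $f(v) = 0$ otherwise. By \eqref{sphere mean} the mean of $f$ on each fiber is at most $1/(2\sqrt{n})$. Given an admissible flow and $\ell > 0$ we set
\begin{equation}\label{define F}
F(v) = \int_{0}^{\ell} f(\phi_{t}v)\,dt.
\end{equation}

\begin{lem}\label{increment}
For $\mu$-almost every $v \in SM$ we have
\[
\max\{r(\gamma_{v}(\ell)),r(\gamma_{v}(-\ell))\}-r(\gamma_{v}(0)) \leq \max\{F(v),F(-v)\}.
\]
\end{lem}

\begin{proof}
By Rademacher's theorem the vectors based at points where $r$ is not differentiable form a null set. The flow preserves null sets. Hence by Fubini's theorem, for almost every $v$ the function $r$ is differentiable at $\gamma_{v}(t)$ for almost every $t$. For such $v$ the Lipschitz function $r \circ \gamma_{v}$ has derivative at most $f(\phi_{t}v)$ almost everywhere, so that $r(\gamma_{v}(\ell))-r(\gamma_{v}(0)) \leq F(v)$. We conclude by applying this to both $v$ and $-v$.
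\end{proof}

\section{Manifolds without conjugate points}\label{sec:conjugate}

Throughout this section $M$ is a $\delta$-hyperbolic $n$-manifold, $\phi_{t}$ is the geodesic flow, and $r$ is the distance to a fixed point. If the injectivity radius is at least $2\ell$ then $d(\gamma_{v}(-\ell),\gamma_{v}(\ell)) = 2\ell$ for every $v$. Lemmas \ref{escape} and \ref{increment} then show that
\begin{equation}\label{key geodesic}
\max\{F(v),F(-v)\} \geq \ell-2\delta
\end{equation}
for almost every $v \in SM$.

\begin{proof}[Proof of Theorem \ref{conjugate theorem}]
Set $a = 1/\sqrt{n}$ and $\ell = 4\delta/(1-a)$. Since $n \geq 2$ we have $(1-a)^{2} > 1/12$ and $\ell < 14\delta$, so \eqref{key geodesic} applies. Let $u$ be a test function. We bound the maximum in \eqref{key geodesic} by the sum, multiply by $u(\pi v)$, and integrate. The invariance of $\mu$ under the flip and the flow gives
\begin{equation}\label{first integration}
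(\ell-2\delta)\int_{M}u \leq 2\int_{SM}u(\pi v)F(v)\,d\mu = 2\int_{0}^{\ell}\int_{SM}u(\pi \phi_{-t}v)f(v)\,d\mu\,dt.
\end{equation}
For $t \geq 0$ we have
\[
u(\pi\phi_{-t}v) \leq u(\pi v)+\int_{0}^{t}\langle -\nabla u,\phi_{-s}v\rangle_{+}\,ds.
\]
We multiply this by $f(v)$, use $f \leq 1$ in the last term, and integrate over $SM$. By \eqref{sphere mean} and the invariance of $\mu$ we obtain
\[
\int_{SM}u(\pi\phi_{-t}v)f(v)\,d\mu \leq \frac{a}{2}\int_{M}u+\frac{at}{2}\int_{M}|\nabla u|.
\]
Substituting into \eqref{first integration} yields
\[
\big((1-a)\ell-2\delta\big)\int_{M}u \leq \frac{a\ell^{2}}{2}\int_{M}|\nabla u|.
\]
The coefficient on the left equals $2\delta$. Therefore
\[
h(M) \geq \frac{4\delta}{a\ell^{2}} = \frac{(1-a)^{2}}{4a\delta} \geq \frac{\sqrt{n}}{48\,\delta}. \qedhere
\]
\end{proof}

For the expansion estimate we use \eqref{cap} in place of \eqref{sphere mean}.

\begin{proof}[Proof of Theorem \ref{expansion theorem}]
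Set $\ell = 8\delta$ and define
\[
A = \{v \in SE: F(v) \geq 3\ell/4\}, \qquad C = \{v \in SM: f(v) > 1/2\}.
\]
By \eqref{key geodesic} we have $\mu(A) \geq \vol(E)/2$. Let $\tau(v)$ be the measure of the set of times $t \in [0,\ell]$ with $\phi_{t}v \in C$. Then $F(v) \leq (\ell+\tau(v))/2$, so that $\tau \geq \ell/2$ on $A$. For $0 \leq t \leq \ell$ the set $\phi_{t}A$ lies over $N_{\ell}(E)$. Thus \eqref{cap} implies that
\[
\frac{\ell}{4}\vol(E) \leq \int_{A}\tau\,d\mu = \int_{0}^{\ell}\mu(\phi_{t}A \cap C)\,dt \leq \ell\, e^{-n/8}\,\vol(N_{\ell}(E)).
\]
This is the first claim. Applying it repeatedly to concentric balls gives $8\delta H \geq n/8-\log 4$, and the second claim follows since $8\log 4 < 12$.
\end{proof}

\section{Conformal deformations}\label{sec:conformal}

In the proof of Theorem \ref{conjugate theorem} the gradient of $u$ appears because the geodesic flow does not preserve the measure $(u \circ \pi)\mu$. In this section we bend the geodesics so that a small perturbation of this measure becomes invariant. The curvature needed for this is only of order $|\nabla \log u|/n$. Convexity of the distance functions lets us control its effect.

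\subsection{The deformed flow}
Let $N$ be an $m$-manifold with metric $g$ and let $w > 0$ be a smooth function on $N$. We set $Y = \nabla w/((m-1)w)$ and consider the unit speed curves that satisfy
\begin{equation}\label{thermostat}
\nabla_{\gamma'}\gamma' = Y-\langle Y,\gamma'\rangle \gamma'.
\end{equation}
These are the geodesics of the conformal deformation $w^{2/(m-1)}g$, parametrized by arclength for $g$. The following property of these curves is well known; see \cite{DM96}, \cite{Woj00}.

\begin{lem}\label{invariant measure}
Equation \eqref{thermostat} defines an admissible flow on $SN$ that preserves $(w \circ \pi)\mu$.
\end{lem}

\begin{proof}
The equation defines the vector field $G+Z$ on $SN$, where $G$ generates the geodesic flow and $Z$ is the vertical field $Z(v) = Y-\langle Y,v\rangle v$. Its orbits project to unit speed curves in a complete manifold, so they exist for all time. The equation is unchanged by reversing time, which gives $\gamma_{-v}(t) = \gamma_{v}(-t)$.

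The field $G$ has zero divergence with respect to $\mu$. On each fiber $Z$ is the spherical gradient of the linear function $v \mapsto \langle Y,v\rangle$, so its divergence is $-(m-1)\langle Y,v\rangle$. Hence
\[
\mathrm{div}_{\mu}\big((w\circ \pi)(G+Z)\big) = \langle \nabla w,v\rangle-(m-1)w\langle Y,v\rangle = 0. \qedhere
\]
\end{proof}

\subsection{Manifolds without focal points}
For the rest of this section $M$ is simply connected and has no focal points. We use this only through the following standard consequence: for each $p \in M$ the function $d_{p} = d(p,\cdot)$ is smooth on $M \setminus \{p\}$ and has nonnegative Hessian there. It gives a chord estimate of Schur type.

\begin{lem}\label{chord}
Let $\gamma:[-\ell,\ell] \rightarrow M$ be a smooth unit speed curve with geodesic curvature $\kappa(t) = |\nabla_{\gamma'}\gamma'|$. Then
\[
d(\gamma(-\ell),\gamma(\ell)) \geq 2\ell-\int_{-\ell}^{\ell}(\ell-t)\kappa(t)\,dt.
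\]
\end{lem}

\begin{proof}
Set $p = \gamma(-\ell)$ and $q(t) = d_{p}(\gamma(t))$. Wherever $q > 0$ we have
\[
q'' = \mathrm{Hess}\,d_{p}(\gamma',\gamma')+\langle \nabla d_{p},\nabla_{\gamma'}\gamma'\rangle \geq -\kappa.
\]
Since $\gamma$ has unit speed, the zeros of $q$ are isolated. At an interior zero $q'$ jumps from $-1$ to $1$, and the right derivative of $q$ at $-\ell$ is $1$. It follows that $q'(s) \geq 1-\int_{-\ell}^{s}\kappa(t)\,dt$ for all but finitely many $s$. Integration over $[-\ell,\ell]$ completes the proof.
\end{proof}

It costs nothing extra to prove the main estimate on a submanifold. For an isometric immersion with second fundamental form $\II$ we write $|\II|(x)$ for the maximum of $|\II(v,v)|$ over unit vectors $v$ at $x$.

\begin{prop}\label{submanifold}
Suppose that $M$ is $\delta$-hyperbolic, and let $\iota: N \rightarrow M$ be an isometric immersion of a complete $m$-manifold, $m \geq 2$. Then every test function $u$ on $N$ satisfies
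\[
\int_{N}u \leq 192\,\delta \int_{N}\left(\frac{|\nabla u|}{m-1}+|\II|\,u\right).
\]
\end{prop}

\begin{proof}
Set $a = 1/\sqrt{m}$ and $\ell = 4\delta/(1-a)$. Let $K$ be the support of $u$ and let $K'$ be its closed $\ell$-neighborhood in $N$, which is compact. For $\e > 0$ we set $w = u+\e$. We let $\phi_{t}$ be the flow of Lemma \ref{invariant measure} and write $\mu_{w} = (w\circ\pi)\mu$ for its invariant measure.

Fix $o \in M$. The function $r = d(o,\iota(\cdot))$ is $1$-Lipschitz on $N$, and we use it to define $f$ and $F$ on $SN$ by \eqref{define f} and \eqref{define F}. By \eqref{thermostat} the geodesic curvature of $\iota \circ \gamma_{v}$ in $M$ at time $t$ is at most $k(\gamma_{v}(t))$, where
\[
k = \frac{|\nabla u|}{(m-1)w}+|\II|.
\]
Lemmas \ref{escape}, \ref{increment}, and \ref{chord} then show for almost every $v \in SN$ that
\begin{equation}\label{key thermostat}
\ell-2\delta \leq F(v)+F(-v)+\int_{-\ell}^{\ell}(\ell-t)\,k(\pi\phi_{t}v)\,dt.
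\end{equation}

We integrate \eqref{key thermostat} over $SK$ against $\mu_{w}$. For $|t| \leq \ell$ we have $\phi_{t}(SK) \subset SK'$. Thus any nonnegative Borel function $\Phi$ on $SN$ satisfies
\[
\int_{SK}\Phi \circ \phi_{t}\,d\mu_{w} \leq \int_{SK'}\Phi\,d\mu_{w}.
\]
The measure $\mu_{w}$ is invariant under the flip, the fiber means of $f$ are at most $a/2$, and $\int_{-\ell}^{\ell}(\ell-t)\,dt = 2\ell^{2}$. We conclude that
\[
(\ell-2\delta)\int_{K}w \leq a\ell\int_{K'}w+2\ell^{2}\int_{K'}\left(\frac{|\nabla u|}{m-1}+|\II|\,w\right).
\]
The compact sets $K$ and $K'$ do not depend on $\e$, so we can let $\e \rightarrow 0$. Since $(1-a)\ell-2\delta = 2\delta$, this gives the desired inequality with the constant
\[
\frac{\ell^{2}}{\delta} = \frac{16\,\delta}{(1-a)^{2}} \leq 192\,\delta. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{focal theorem} and Corollary \ref{filling corollary}]
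Taking $N = M$ in Proposition \ref{submanifold} gives \eqref{functional} with $c = (n-1)/(192\delta)$. This proves the theorem. The spectral bound in the corollary follows from Cheeger's inequality $\la_{0} \geq h^{2}/4$ \cite{Che70}.

Now let $T$ be a compactly supported integral $(n-1)$-cycle. Since $M$ is diffeomorphic to $\R^{n}$, we have $T = \p V$ for a compactly supported integral $n$-current $V$. Such a current is given by integration against an integer valued function $u$ of bounded variation. We have $\Mass(V) = \int_{M}|u|$, and $\Mass(T)$ is the total variation of $u$. The total variation of $|u|$ is at most that of $u$, so \eqref{functional} applied to $|u|$ gives $c\,\Mass(V) \leq \Mass(T)$.
\end{proof}

\section{Rotationally symmetric examples}\label{sec:examples}

It remains to prove Theorem \ref{sharp theorem}. The ratio of boundary area to volume for a unit hemisphere of dimension $n$ is of order $\sqrt{n}$. We will insert a region comparable to a hemisphere into a hyperbolic manifold without creating conjugate points.

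Fix $s \in (0,1)$, to be chosen later. Let $\chi:[0,\infty) \rightarrow [0,1]$ be a smooth nonincreasing function that equals $1$ on $[0,s]$ and has compact support in $[0,1)$. We define
\[
w_{0}(\rho) = \frac{1}{\sqrt{1+\rho^{2}}}, \qquad w_{1}(\rho) = \frac{\chi(\rho)}{\sqrt{1-\rho^{2}}}, \qquad w = \frac{w_{0}+w_{1}}{2},
\]
with $w_{1}(\rho) = 0$ for $\rho \geq 1$. In polar coordinates on $\R^{n}$ we consider the metric
\begin{equation}\label{example metric}
g = w(\rho)^{2}\,d\rho^{2}+\rho^{2}g_{S^{n-1}}.
\end{equation}
It is smooth at the origin, since near $0$ the function $w$ is a smooth function of $\rho^{2}$ with $w(0) = 1$. It is complete since $\int_{0}^{\infty}w = \infty$. Replacing $w$ by $w_{0}$ in \eqref{example metric} gives the metric $g_{0}$ of $\mathbb{H}^{n}$. Replacing it by $(1-\rho^{2})^{-1/2}$ gives the unit hemisphere.

\begin{lem}\label{no conjugate}
The metric $g$ has no conjugate points.
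\end{lem}

\begin{proof}
If a geodesic has a pair of conjugate points then the index form of a slightly longer segment takes a negative value. This persists for nearby geodesics. It therefore suffices to consider geodesics that miss the origin.

Such a geodesic lies in a totally geodesic $2$-plane $P$ through the origin, on which we use polar coordinates $(\rho,\theta)$. After choosing an orientation, Clairaut's relation gives a constant $c > 0$ with
\[
\rho^{2}\theta' = c, \qquad w(\rho)^{2}(\rho')^{2} = 1-c^{2}/\rho^{2}.
\]
The distance to the origin has second derivative $c^{2}/(\rho^{3}w(\rho)) > 0$ along the geodesic. Hence $\rho$ decreases from infinity to its minimum value $c$ and then increases to infinity. We normalize so that the minimum occurs at $t = 0$ and $\theta = 0$, and we denote the resulting geodesic by $\gamma_{c}$. It is symmetric under $(t,\theta) \mapsto (-t,-\theta)$. For $t > 0$ it is given by $\theta = \Theta(c,\rho)$, where
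\begin{equation}\label{angle}
\Theta(c,\rho) = \int_{c}^{\rho}\frac{c\,w(x)}{x\sqrt{x^{2}-c^{2}}}\,dx = \int_{0}^{\arccos(c/\rho)}w(c\sec\alpha)\,d\alpha.
\end{equation}

We claim that for $0 < c < \rho$ we have
\begin{equation}\label{angle claim}
0 < \Theta(c,\rho) < \frac{\pi}{2}, \qquad \p_{c}\Theta(c,\rho) < 0.
\end{equation}
Formula \eqref{angle} is linear in $w$. Thus $\Theta = (\Theta_{0}+\Theta_{1})/2$, where the smooth function $\Theta_{i}$ is defined using $w_{i}$. The function $w_{0}$ is positive, decreasing, and at most $1$, so the second expression in \eqref{angle} shows that $\Theta_{0}$ satisfies \eqref{angle claim}. To treat $\Theta_{1}$ we define for $0 < c < y < 1$,
\[
\psi(c,y) = \int_{c}^{y}\frac{c\,dx}{x\sqrt{x^{2}-c^{2}}\sqrt{1-x^{2}}} = \arccos\left(\frac{c\sqrt{1-y^{2}}}{y\sqrt{1-c^{2}}}\right),
\]
and we set $\psi(c,y) = 0$ for $c \geq y$. This function takes values in $[0,\pi/2]$ and is nonincreasing in $c$. Writing $\chi(x) = \int_{x}^{1}(-\chi'(y))\,dy$ and changing the order of integration gives
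\[
\Theta_{1}(c,\rho) = \int_{s}^{1}\psi(c,\min\{\rho,y\})\,(-\chi'(y))\,dy.
\]
Since $-\chi'(y)\,dy$ is a probability measure, $\Theta_{1}$ also takes values in $[0,\pi/2]$ and is nonincreasing in $c$. This proves \eqref{angle claim}.

Let $e_{3},\dots,e_{n}$ be a Euclidean orthonormal basis of $P^{\perp}$. The reflections in the hyperplanes $e_{j}^{\perp}$ are isometries of $g$ that fix $\gamma_{c}$. They split the normal bundle of $\gamma_{c}$ into parallel line fields that are preserved by the Jacobi operator, namely the lines $\R e_{j}$ and the normal line within $P$. The normal Jacobi equation therefore splits into scalar equations. By Sturm's separation theorem it suffices to find a solution without zeros for each of them.

Consider the Killing field that rotates the axis $\{\theta = 0\}$ of $P$ toward $e_{j}$. Its restriction to $\gamma_{c}$ is the Jacobi field $(\rho\cos\theta)e_{j}$, which has no zeros by \eqref{angle claim}. For the normal line within $P$ we use the normal component of the Jacobi field $J = \p_{c}\gamma_{c}$. At $t = 0$ we have $J = \p_{\rho}$, which is normal and nonzero. For $t > 0$ we differentiate the relation $\theta = \Theta(c,\rho)$ with respect to $c$ to get
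\[
(d\theta-\p_{\rho}\Theta\,d\rho)(J) = \p_{c}\Theta \neq 0.
\]
The $1$-form on the left vanishes on $\gamma_{c}'$, so the normal component of $J$ is nonzero. The same holds for $t < 0$ by symmetry.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp theorem}]
We first check hyperbolicity. Let $d$ and $d_{0}$ be the distances defined by $g$ and $g_{0}$. Since $g \geq g_{0}/4$ we have $d \geq d_{0}/2$. In the other direction, the $g$-length of a curve exceeds its $g_{0}$-length by at most $\frac{1}{2}\int w_{1}(\rho)\,|d\rho|$. Along a $g_{0}$-geodesic the function $\rho$ has at most two intervals of monotonicity, and $\int_{0}^{1}w_{1} \leq \pi/2$. Therefore
\[
\tfrac{1}{2}d_{0} \leq d \leq d_{0}+\tfrac{\pi}{2}.
\]
Hyperbolicity of geodesic spaces is quantitatively invariant under quasi-isometries \cite[III.H.1]{BH99}. Hence $g$ is $\delta_{0}$-hyperbolic for a constant $\delta_{0}$ independent of $n$, $s$, and $\chi$.

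We next choose $s$. On $[0,s]$ we have
\begin{equation}\label{compare hemisphere}
\tfrac{1}{2}(1-\rho^{2})^{-1/2} \leq w(\rho) \leq (1-\rho^{2})^{-1/2}.
\end{equation}
The domain $\{\rho < s\}$ thus shows that $h \leq 2/I(s)$, where
\[
I(s) = \int_{0}^{s}\frac{\rho^{n-1}}{\sqrt{1-\rho^{2}}}\,d\rho.
\]
As $s \rightarrow 1$ this converges to the Wallis integral $\int_{0}^{\pi/2}\sin^{n-1}t\,dt$, which is at least $\sqrt{\pi/(2n)}$. Hence $h \leq 2\sqrt{n}$ once $s$ is close enough to $1$.

For the spectral bound we use the compactly supported Lipschitz function
\[
u = \left(\sqrt{1-\rho^{2}}-\sqrt{1-s^{2}}\right)\mathbf{1}_{\{\rho < s\}}.
\]
By \eqref{compare hemisphere} its Rayleigh quotient for $g$ is at most $4$ times its Rayleigh quotient on the unit hemisphere. As $s \rightarrow 1$ the latter converges to $n$, because $\sqrt{1-\rho^{2}}$ is the first Dirichlet eigenfunction of the hemisphere. Thus we also have $\la_{0} \leq 5n$ for $s$ close enough to $1$. Together with Lemma \ref{no conjugate} this proves the theorem.
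\end{proof}

\end{document}
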